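\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\BP}{\mathbf P}
\newcommand{\BE}{\mathbf E}
\newcommand{\TT}{\mathbb T}
\newcommand{\cI}{\mathcal I}
\newcommand{\sC}{\mathsf C}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{The mobility edge of preferential attachment graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Numerical studies of complex networks show localized eigenvectors at the ends of the spectrum and extended ones in the middle. We prove that the preferential attachment graph has such a transition, and we find its location.

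Suppose that each new vertex brings $m$ edges, where $m$ is a large constant. The adjacency operator of the local limit has purely absolutely continuous spectrum for $|E|<(3+2\sqrt2-o(1))\,m\log m$, and pure point spectrum for $|E|>(3+2\sqrt2+o(1))\,m\log m$. The transition thus lies far outside the bulk, whose width is of order $\sqrt m$.

We also show that the limiting spectral measure has a density, with tail of order $m^2|E|^{-5}$. For large $m$, this proves the conjecture of Montealegre and Vu that the measure has no atoms.
\end{abstract}

\maketitle

\section{Introduction}

The preferential attachment (PA) graph is the standard model of a growing network with a power law degree distribution. Its spectrum has been simulated many times since \cite{FDBV,GKK}; see also \cite{AB}. This literature leaves us with two observations and a question.

\medskip
{\bf Observation 1.} The eigenvalue density has a roughly triangular center and power law tails. The predicted decay is $|E|^{-5}$ \cite{DGMS}.

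{\bf Observation 2.} The eigenvectors of the extreme eigenvalues sit on a few vertices. Eigenvectors further inside are much more spread out.

{\bf Question 3.} Is there a \emph{mobility edge}, that is, an energy independent of the size of the graph which separates the two behaviors? If so, where is it?
\medskip

The rigorous results on eigenvectors concern eigenvalues which grow with the number $n$ of vertices. Flaxman, Frieze and Fenner \cite{FFF} determined any fixed number of top eigenvalues. Montealegre and Vu \cite{MV} proved that the corresponding eigenvectors are localized. They also approximated the limiting spectral measure through truncated graphs, and conjectured that it has no atoms; see \cite{Sal} for atoms of unimodular trees with bounded degrees. For power law graphs with independent edges, Buc-d'Alch\'e and Knowles \cite{BK} proved semilocalization at energies much larger than $\sqrt{\log n/\log\log n}$. These localization theorems cover a vanishing fraction of the spectrum. A dense version of the PA graph is treated in \cite{MR}, and mobility edges of bipartite power law graphs are studied numerically in \cite{Sl}.

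Much more is known for the Anderson model on a regular tree, where the disorder is a potential with a density. There one has localization \cite{AM}, extended states \cite{Klein,AW}, and the mobility edge at large degree \cite{Bap,AL,LL}. When the graph itself is the only source of disorder, absolutely continuous spectrum is known for Galton--Watson trees with concentrated degrees \cite{ArB}. Its absence is known for barely supercritical percolation on trees \cite{BO}. Erd\H os--R\'enyi graphs with degree of order $\log n$ have a transition to a semilocalized phase \cite{ADK}. The PA graph is outside all these settings, since its disorder is discrete and its degrees have infinite variance.

In this paper we answer Question 3 when the number $m$ of edges per vertex is a large constant. We determine the spectral type at all energies outside a window of relative width $o(1)$ around an explicit point. We also prove the no-atom conjecture and the tail exponent of Observation 1 for such $m$.

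\section{New results}

\subsection{The model}
In the graph $G_{m,n}$, the vertices $1,\dots,n$ arrive in turn, and each sends $m$ edges to endpoints chosen proportionally to the current degrees. As $n\to\infty$, the neighborhood of a uniform vertex converges to the \emph{P\'olya point tree} $(\TT,o)$. This was proved in \cite{BBCS}, and in \cite{GHHR} for the version with loops used in \cite{MV}. We use nothing else about $G_{m,n}$.

Every vertex of $\TT$ has a position $x\in(0,1]$. A \emph{$(k,\alpha)$-family at $x$} consists of
\begin{itemize}
\item $k$ \emph{old} children, with independent uniform positions in $[0,x]$;
\item \emph{young} children at the points of a Poisson process of intensity $\gamma/x$ on $[x,1]$, where $\gamma$ is an independent Gamma variable with shape $\alpha$ and scale $1$.
\end{itemize}
The position of the root has density $2x$, and its children form an $(m,m)$-family. An old vertex has an $(m,m+1)$-family and a young vertex has an $(m-1,m)$-family. Given the positions of their parents, the families are independent. A vertex at $x$ thus has degree about $m/x$.

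Since $\TT$ is unimodular, its adjacency operator $A$ is almost surely essentially self-adjoint on finitely supported vectors \cite{Bor}. Let $\mu_o$ be the spectral measure of $A$ at the root. The empirical spectral distribution of $G_{m,n}$ converges to $\mu_m:=\BE\mu_o$ \cite{Bor}.

\subsection{The mobility edge}
Set
$$E_*=(3+2\sqrt2)\,m\log m .$$
We write $P_\lambda$ for the projection onto $\ker(A-\lambda)$, and $|v|$ for the distance from $v$ to $o$.

\begin{theorem}\label{main}
For every $\ve\in(0,1)$ there is $m_0$ such that the following holds for $m\ge m_0$.
\begin{enumerate}[(i)]
\item Almost surely, $A$ has purely absolutely continuous spectrum in $\{|E|<(1-\ve)E_*\}$, and $\mu_o$ has a positive density at almost every point of this interval.
\item Almost surely, $A$ has pure point spectrum in $\{|E|>(1+\ve)E_*\}$. For every compact interval $I$ in this set there are $C,c>0$ such that, for all $r$,
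$$\BE\sum_{|v|=r}\ \sum_{\lambda\in I}|P_\lambda(o,v)|^2\le Ce^{-cr}.$$
\end{enumerate}
\end{theorem}

\subsection{The limiting spectral measure}

\begin{theorem}\label{dos}
For all large $m$, the measure $\mu_m$ is absolutely continuous. In particular, it has no atoms. Its density $\rho_m$ is locally bounded and almost everywhere positive. There are absolute constants $C,c>0$ such that
$$c\,m^2|E|^{-5}\le\rho_m(E)\le C\,m^2|E|^{-5}\qquad\text{for almost every }|E|\ge m^{4/5}.$$
\end{theorem}

The localized phase therefore carries a positive fraction of the spectrum, of order $m^{-2}\log^{-4}m$. The power law tail is often attributed to localized eigenvectors. Our theorems show that it is already present between $m^{4/5}$ and $(1-\ve)E_*$, where the states are extended.

\subsection{The finite graph}
Let $A_n$ be the adjacency matrix of $G_{m,n}$. For a real, continuous, compactly supported $f$, put
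$$\Theta_f(s,r)=\lim_{n\to\infty}\frac1n\,\BE\sum_{\mathrm{dist}(v,w)\le r}\big|\big(e^{isA_n}f(A_n)\big)_{vw}\big|^2 .$$
This is the mass that a wave packet, started at a random vertex, keeps within distance $r$ at time $s$. The total mass is $\int f^2d\mu_m$.

\begin{coro}\label{finite}
Let $\ve$ and $m$ be as in Theorem \ref{main}.
\begin{enumerate}[(i)]
\item Let $I\subset\{|E|<(1-\ve)E_*\}$ be a compact interval and let $\delta>0$. With high probability, every orthonormal eigenbasis of $A_n$ contains only $o(n)$ vectors with eigenvalue in $I$ and sup-norm at least $\delta$. If $f$ is supported in $I$, then $\lim_{s\to\infty}\Theta_f(s,r)=0$ for every $r$.
\item If $f$ is supported in $\{|E|>(1+\ve)E_*\}$, then $\lim_{r\to\infty}\inf_s\Theta_f(s,r)=\int f^2d\mu_m$.
\end{enumerate}
\end{coro}

\subsection{Remarks}
The constant in $E_*$ has the following origin. At energy $E$, a vertex of degree $d$ has effective potential $d/E$, so the hubs of degree about $E^2$ are resonant. In the sum of $|(E-A)^{-1}_{ov}|$ over $v$, an ordinary vertex on the path has weight $b=(m/E)\log(E^2/m)$. A resonant hub followed by $k$ ordinary vertices has weight $(k+1)ab^k$, where $a=4(m/E)\log E$. The critical equation is therefore $a=(1-b)^2$. For $E=c\,m\log m$ it becomes $4c=(c-1)^2$, whose larger root is $3+2\sqrt2$.

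Several ideas come from the theory of the Anderson model. The recursion and the logarithm in $a$ go back to \cite{ATA}; see also \cite{Bap}. Section \ref{sec:loc} uses fractional moments \cite{AM} and a variant of an argument of Graf \cite{Graf}. Section \ref{sec:deloc} uses the resonance mechanism of Aizenman and Warzel \cite{AW}. Cauchy smoothing is due to Lloyd \cite{Lloyd}, and Fourier transforms of the recursion appear in \cite{Klein}. Section \ref{sec:bulk} is a continuity argument of the kind used for local laws, close in spirit to \cite{ArB}.

The localization and resonance arguments need a disorder with a density, and our model has none. The main new step is Proposition \ref{dens}. It shows that the hubs create such a density for one another, and it computes this density asymptotically.

We do not treat small $m$, nor the spectral type inside the window around $E_*$. On the finite graph, our localization statement is the dynamical one above. We make no claim about individual eigenvectors in that phase.

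\section{Notation and tools from linear algebra}

We write $z=E-i\eta$ with $\eta>0$. Since $\TT$ is bipartite, we may assume $E\ge0$. The symbol $o(1)$ refers to $m\to\infty$ and is uniform in $z$. Unless we say otherwise, $C$ and $c$ are absolute constants.

Let $\TT_v$ be the subtree of descendants of $v$. Put $R^v=(z-A_{\TT_v})^{-1}$, $g_v=R^v_{vv}$ and $R=R^o$. Summing over the children $c$ of $v$, we have the standard identities
\begin{equation}\label{rec}
g_v=\Big(z-\sum_cg_c\Big)^{-1},\qquad \im g_v=|g_v|^2\Big(\eta+\sum_c\im g_c\Big)=\eta\sum_w|R^v_{vw}|^2 .
\end{equation}
Consider a descending path $v_0,\dots,v_r$. The \emph{side family} of $v_i$ consists of its children which are not on the path. Let $a_i=z-\sum g_c$, with the sum over this family. Let $J$ be the tridiagonal matrix with diagonal $(a_i)$ and off-diagonal entries $-1$. Then
\begin{equation}\label{path}
R^{v_0}_{v_0v_r}=\prod_{i=0}^rg_{v_i}=\frac1{\det J}.
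\end{equation}

Suppose now that the entries $a_i=E(1-t_i)$ are real. Fix a small $\delta>0$. Call $i$ \emph{quiet} if $|t_i|\le\delta$, and \emph{active} otherwise.

\begin{lemma}\label{schur}
Let $E$ be large. Let $t^{(1)},\dots,t^{(\ell)}$ be the active values, in order. They cut the quiet indices into possibly empty blocks of lengths $k_0,\dots,k_\ell$. Let $D_0,\dots,D_\ell$ be the determinants of these blocks, and put $\tau_j=1/(ED_j)$. Then $((1-2\delta)E)^{k_j}\le D_j\le((1+2\delta)E)^{k_j}$, and
$$\det J=E^\ell\prod_{j=0}^\ell D_j\prod_{j=1}^\ell w_j,\qquad w_j=1-t^{(j)}-\beta_j-\frac{\tau_{j-1}^2}{w_{j-1}} .$$
The last term is absent for $j=1$. The numbers $\beta_j$ depend only on the quiet entries, and $|\beta_j|\le4/E^2$. If $k_\ell=0$, the last diagonal entry of $J^{-1}$ is $1/(Ew_\ell)$.
\end{lemma}

\begin{proof}
By induction, the pivots of Gaussian elimination in a quiet block lie between $(1-2\delta)E$ and $(1+2\delta)E$. So the first and last diagonal entries of its inverse are at most $2/E$, and the corner entry is $1/D_j$. Take the Schur complement onto the active indices and divide it by $E$. The result is tridiagonal, with diagonal $1-t^{(j)}-\beta_j$ and off-diagonal entries $-\tau_j$. Its pivots are the $w_j$.
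\end{proof}

We also use the transfer matrices $T_a=\left(\begin{smallmatrix}a&-1\\1&0\end{smallmatrix}\right)$. The next lemma is proved in the Appendix.

\begin{lemma}\label{tune}
Let $M\in SL_2(\mathbb R)$ and let $e\in\mathbb R^2$ be a unit vector. The set of $(a_1,\dots,a_4)\in[-10^9,10^9]^4$ with $\|MT_{a_1}T_{a_2}T_{a_3}T_{a_4}e\|\le1/2$ has volume at least $c/\|M\|$.
\end{lemma}

\section{Tools from probability}\label{sec:prob}

\step{Families and paths.}
The union of independent $(k,\alpha)$- and $(k',\alpha')$-families at $x$ is a $(k+k',\alpha+\alpha')$-family. We can therefore split a family into independent parts. We call a family \emph{full} if $|k-m|\le2$ and $|\alpha-m|\le2$.

The old children have intensity $k/x$ on $[0,x]$. If we select one of them, the remaining children form an independent $(k-1,\alpha)$-family. By the Mecke formula, the young children have intensity $\alpha/x$ on $[x,1]$, and after selecting one we are left with an independent $(k,\alpha+1)$-family.

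Iterating gives the \emph{path formula}. An expected sum over the paths of length $r$ from a vertex at $x_0$ is an integral over the positions $x_1,\dots,x_r$, with weight $\prod_{i<r}n_i/x_i$, where $m-1\le n_i\le m+1$. Given the positions, the side families are independent and full. Their parameters depend only on the type of $v_0$ and on the \emph{orientations} of the adjacent path edges, that is, on which endpoint has the smaller position.

\step{Cauchy smoothing.}
The \emph{smoothing} of a complex random variable $w$ is the real variable $\re w+|\im w|\sC$, where $\sC$ is an independent standard Cauchy variable. Its law is the average of the harmonic measures seen from $w$. In law, smoothing commutes with $w\mapsto1/w$ and with sums of independent variables from the same half-plane. If $w$ is not real, then $\BE|\im(1/w)|$ is $\pi$ times the density of the smoothing at $0$.

\begin{lemma}\label{jensen}
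Let $a_0,\dots,a_r$ be independent with $\im a_i<0$, and let $s>0$. Replacing the $a_i$ by their smoothings does not decrease $\BE|\det J|^{-s}$.
\end{lemma}

\begin{proof}
Replace the entries one at a time. The determinant is affine in $a_i$, and almost surely it is not identically zero. It has no zero with $\im a_i<0$. Indeed, a null vector would vanish at $i$, and would then be a null vector for every $a_i$. So $\log|\det J|$ equals its Poisson average in $a_i$, and Jensen's inequality applies.
\end{proof}

\step{The splitting bound.}
Let $X_1,X_2$ be independent, with densities at most $D$. Let $B_i$ be an event determined by the randomness of the $i$th summand. Conditioning on that summand shows that the law of $X_1+X_2$, restricted to $B_1\cup B_2$, has density at most $D(\BP[B_1]+\BP[B_2])$. In particular, the density of $X_1+X_2$ at $c_1+c_2+y$ is at most $D\sum_i\BP[|X_i-c_i|\ge|y|/2]$.

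\step{Three standard inequalities.}
The first two can be found in \cite{Pet}. The last two also hold for Poisson sums, by approximation. The $X_i$ are independent.
\begin{itemize}
\item (Esseen) $\sup_y\BP[y\le X\le y+1]\le C\int_{-1}^1|\BE e^{i\xi X}|\,d\xi$.
\item (Rosenthal) $\|\sum(X_i-\BE X_i)\|_p\le C_p\big((\sum\BE|X_i|^2)^{1/2}+(\sum\BE|X_i|^p)^{1/p}\big)$ for $p\ge2$.
\item (Chernoff) If $0\le X_i\le1$ and $j\ge3$, then $\BP[\sum X_i\ge j]\le(\sum\BE X_i)^j$.
\end{itemize}

\section{The bulk of the spectrum}\label{sec:bulk}

Up to energy $m^{4/5}$, a law of large numbers is enough.

\begin{prop}\label{bulk}
Let $m$ be large, $0\le E\le m^{4/5}$ and $0<\eta\le m^{4/5}$. Then $\BE(\eta+\sum_c\im g_c)^{-2}\le m^4$, where $c$ runs over the children of the root. In particular, $\BE|R_{oo}|^2\le m^4$.
\end{prop}

Put $\sigma=\max(|z|,\sqrt m)$, $\zeta=z/\sigma$ and $\kappa=m/\sigma^2$. Then $m^{-0.6}/2\le\kappa\le1$, and either $|\zeta|=1$ or $\kappa=1$. For a vertex at $x$, put
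$$u=x/\kappa,\qquad Y=\sigma g,\qquad t=\sigma^{-2}\sum_cY_c,\qquad \cI=|\im\zeta|+\im t .$$
Thus $Y=1/(\zeta-t)$ and $|Y|\le1/\cI$. We mark old vertices by $-$ and young vertices by $+$, and define
$$h=\int_0^1\BE Y^+_x\,dx,\qquad V=\sum_\pm\int_0^1\BE|Y_x^\pm|^2dx,\qquad \Phi(h)=\int_0^1\frac{x\,dx}{\zeta x-\kappa h}.$$
Let $p=1000$. We will prove the following bounds, for both types and all $x$:
\begin{enumerate}[(B1)]
\item $1/K\le|h|\le K$ and $\im h\ge\kappa/K$;
\item $V\le m^{0.02}$;
\item $\|Y\|_p\le m^{3/4}$;
\item $\|1/\cI\|_{100p}\le m^2$.
\end{enumerate}
The constant $K$ comes from the next lemma, which is proved in the Appendix.

\begin{lemma}\label{stab}
There are absolute constants $K\ge4$ and $c_0>0$ with the following property. Suppose that $h$ satisfies {\rm(B1)} and that $|h-\BE\Phi(\lambda h)|\le c_0\kappa$, for some real random variable $\lambda$ with $|\lambda-1|\le c_0$. Then $h$ satisfies {\rm(B1)} with $K/2$ in place of $K$, and $h=1/\zeta+O(\kappa\log(2/\kappa))$.
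\end{lemma}

\begin{proof}[Proof of Proposition \ref{bulk}]
The root has one more old child than a young vertex, so it is enough to prove (B4).

At $\eta=m^{4/5}$ we have $|\im\zeta|\ge1/\sqrt2$. Hence $|Y|\le\sqrt2$, $\BE|t|\le C/u$ and $h=1/\zeta+o(1)$, and (B1)--(B4) hold. All four quantities are continuous in $\eta$, by the resolvent identity and, for (B4), Harnack's inequality. So it suffices to assume (B1)--(B4) and improve them strictly.

\step{Step 1: Concentration.} Put $\Delta=ut-\gamma h/m$. We claim that
\begin{equation}\label{Delta}
\|\Delta\|_p\le m^{-0.18}\kappa(1+u).
\end{equation}
We have $ut=(x/m)\sum Y_c$. By Rosenthal's inequality given $\gamma$,
$$\|ut-\BE[ut\mid\gamma]\|_p\le C\sqrt{xV/m}+C(x/m)^{1-1/p}m^{3/4}.$$
If $k$ is the number of old children, then
$$\BE[ut\mid\gamma]-\frac{\gamma h}m=\frac km\int_0^x(\BE Y^-_y-\BE Y^+_y)\,dy+\frac{k-\gamma}m\int_0^x\BE Y_y^+dy .$$
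The last term has $L^p$ norm at most $C\sqrt{xV/m}$.

To compare the two types at a position $y$, add an independent old child, with value $Y'$, to a young vertex. This changes $Y^+$ into $\tilde Y=Y^++\sigma^{-2}Y'Y^+\tilde Y$. The Gamma densities with shapes $m+1$ and $m$ have ratio $\gamma/m$. Hence $\BE Y^-=\BE[(\gamma/m)\tilde Y]$, and $\|(\gamma/m)\tilde Y\|_2\le Cm^{3/4}$ by (B3). By Cauchy--Schwarz and the independence of $Y^+$ and $Y'$,
$$|\BE Y_y^--\BE Y_y^+|\le m^{-1/2}\|Y_y^+\|_2+C\kappa m^{-1/4}\|Y_y^+\|_2\|Y'\|_2 .$$
Since $\|Y'\|_2^2\le\min(m^{3/2},V/y)$, the integral over $[0,x]$ is at most $\sqrt{xV/m}+\kappa m^{-0.22}$. Finally, $\sqrt{xV/m}\le2m^{-0.19}\kappa\sqrt u$. This proves \eqref{Delta}.

\step{Step 2: Improving (B1) and (B2).} Put $d=\zeta u-\gamma h/m$, so that $Y=u/(d-\Delta)$. Define the events
$$\Gamma=\{|\gamma/m-1|\le m^{-0.4}\},\qquad \mathcal G=\Gamma\cap\{|\Delta|\le m^{-0.1}\kappa(1+u)\}.$$
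Then $\BP[\mathcal G^c]\le2m^{-80}$. On $\Gamma$ we have $|\im d|\ge c\kappa$, and $|d|\ge u/2$ when $u>4K$. If $|\zeta|=1$, we also have $|d|\ge|u-\gamma|h|/m|$. Consequently, on $\Gamma$,
$$|d|\ge c\kappa(1+u),\qquad \frac u{|d|}\le\frac C\kappa,\qquad\int_0^1\frac{u(1+u)}{|d|^2}\,dx\le C .$$
On $\mathcal G$ it follows that $|Y|\le2u/|d|$ and $|Y-u/d|\le2u|\Delta|/|d|^2$. Off $\mathcal G$ we use (B3). We obtain
$$V\le C,\qquad h=\BE[\Phi(\gamma h/m)\mid\Gamma]+O(m^{-0.1}\kappa).$$
This improves (B2), and Lemma \ref{stab} improves (B1).

\step{Step 3: Improving (B4).} We show that
\begin{equation}\label{negmom}
\|1/\cI\|_{100p}\le Cm^{0.9}(1+u).
\end{equation}
The right side is at most $Cm^{1.5}$. If $|\im\zeta|\ge m^{-0.3}$, there is nothing to prove. Otherwise, put $w=1/2$ if $\kappa\ge m^{-0.4}$, and $w=m^{-0.3}$ if $\kappa<m^{-0.4}$. In the second case $\zeta$ and $h$ are both $1+O(w)$, by Lemma \ref{stab}.

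In both cases, a vertex with $u\in[1-w,1]$ satisfies $|d-\Delta|\le Cw$ and $|\im(d-\Delta)|\ge c\kappa$ on $\mathcal G$. So, with probability at least $1/2$, it has $\im Y\ge c\kappa/w^2$. Call such a vertex \emph{good}.

Now take any vertex, with scaled position $u$. If $u\ge1-w/2$, each old child is good with probability at least $w/(4u)$. If $u<1-w/2$, the number of good young children is Poisson with mean at least $\gamma w/(4u)$. There are therefore at least $cmw/(1+u)$ good children, except on an event of probability at most $\exp(-cm^{0.1})$ in the first case and $(1+w/(8u))^{-m/2}$ in the second. Both bounds are smaller than any fixed power of $x/m$. Outside the exceptional event,
$$\im t\ge\frac{c\kappa^2}{w(1+u)}\ge\frac{cm^{-0.9}}{1+u}.$$

On the exceptional event a crude bound is enough. By (B3) and (B4),
$$\BE(\im Y)^{-1}\le\|1/\cI\|_2\|\zeta-t\|_4^2\le Cm^4x^{-2}.$$
Thus an old child of a vertex at $x$ satisfies $\BE(\im Y')^{-1/4}\le Cmx^{-1/2}$. Bound $\sigma^2\im t$ from below by the geometric mean of $\im Y'$ over $800p$ old children. This gives $\|1/\cI\|_{200p}\le(m/x)^C$, and Cauchy--Schwarz completes the proof of \eqref{negmom}.

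\step{Step 4: Improving (B3).} Let $B=\Gamma^c\cup\{|\Delta|>|d|/2\}$. Off $B$ we have $|Y|\le C/\kappa$. By \eqref{Delta}, $\BP[B]^{1/p}$ is at most $Cm^{-0.18}$ for $u\le4K$, and at most $Cm^{-0.18}\kappa$ for $u>4K$. Since $u\le1/\kappa$, H\"older's inequality and \eqref{negmom} give
\[\|Y\|_p\le C/\kappa+\|1/\cI\|_{100p}\,\BP[B]^{0.99/p}\le Cm^{0.73}.\qedhere\]
\end{proof}

\section{Densities at large energies and proof of Theorem \ref{dos}}\label{sec:dens}

From now on $E\ge m^{4/5}$ and $0<\eta\le E^{-10}$. We put $\kappa=m/E^2$ and $u=x/\kappa\in(0,1/\kappa]$. For a family at $x$, define the \emph{real} variable $t$ by letting $E(1-t)$ be the smoothing of $z-\sum_cg_c$. Let $Y$ be the smoothing of $Eg$. Then \eqref{rec} becomes, in law,
\begin{equation}\label{real}
t=E^{-2}\sum_cY_c+\frac\eta E\,\sC,\qquad Y=\frac1{1-t}.
\end{equation}
Most children have $Y\approx1$, so we expect $t\approx\gamma/(mu)$. We need this at the level of densities.

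\begin{prop}\label{dens}
Fix $\delta\in(0,1/20)$ and let $m$ be large. There are functions $0\le\underline q_u(t)\le\bar q_u(t)$, independent of $\eta$, such that the density of $t$ lies between them for every full family, and:
\begin{enumerate}[(a)]
\item $\bar q_u\le me^u$;
\item $\int_0^{1/\kappa}\bar q_u(t)\,du/u\le C_\delta|t|^{-1/16}$ for $|t|\ge\delta$;
\item $\int_{1/2}^2\underline q_u(t)\,du/u$ and $\int_0^{1/\kappa}\bar q_u(t)\,du/u$ are both $1/t+o(1)$, uniformly for $|t-1|\le1/4$;
\item $\int_0^2\int_{-\delta}^\delta\bar q_u(t)\,dt\,du/u=o(1)$;
\item $c\le\int_0^{1/\kappa}u\,\underline q_u(1)\,du\le\int_0^{1/\kappa}u\,\bar q_u(1)\,du\le C$.
\end{enumerate}
Moreover, $\BP[|t|>\delta]\le10/(\delta u)$ for every full family.
\end{prop}

\begin{proof}
Cut the tree at a finite depth. Give the vertices at that depth independent real values $g=1/(E(1-t))$, with $t$ uniform on $[0.9/u,1.1/u]$. These values act as a potential on the previous level. The truncated operators eventually agree with $A$ on any finitely supported vector, so their resolvents converge as the depth grows. The smoothed densities are averages of bounded Poisson kernels, so they converge pointwise. It therefore suffices to prove the bounds at every finite depth.

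We use induction. Let $q_u$ be the density of $t$ for a vertex of either type. The hypotheses are:
\begin{enumerate}[(H1)]
\item $\int_0^{1/\kappa}q_u(t)\,du\le30$ for $1/5\le t\le3/2$;
\item $\BE\min(|t|,L)\le10\sqrt L/u$ for all $L\ge1$;
\item $\BP[1/5\le t\le2/3]\ge1/2$ for $2\le u\le4$;
\item $q_u\le me^u$.
\end{enumerate}
They hold for the boundary values. Assume that they hold for the children. Consider a $(k,\alpha)$-family at $x$ with $k,\alpha\le m+2$ and with $N$ children, and write $q$ for the density of its variable $t$. When we split a family, we assign the Cauchy term in \eqref{real} to one of the parts; Steps 1--4 hold with or without this term. Put
$$\theta=m^{-0.59},\qquad w=m^{-0.45},$$
and note that $\kappa\log E\le\theta$.

\step{Step 1: Truncated moments.} By (H1), for either type,
\begin{equation}\label{tail}
\int_0^1\BP[Y_y\in ds]\,dy\le\frac{30\kappa}{s^2}\,ds\qquad\text{on }\{|s|\ge2\}.
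\end{equation}
If $|Y|\le2$, then $|Y-1|\le3\min(|t|,1)$. Together with (H2), this gives
\begin{equation}\label{trunc}
\int_0^1\BE\min(|Y_y-1|,L)\,dy\le C\kappa\log(EL)\qquad(L\ge1).
\end{equation}
The children have intensity at most $(m+2)/x$. Hence
$$\BE\min(|t|,L)\le\frac{m+2}{mu}\big(1+C\kappa\log(EL)\big)+CE^{-5}\sqrt L\le\frac{10\sqrt L}u .$$
This is (H2) for the family. It also proves the last claim of the proposition.

Now let $E^{-4}\le u\le\log m$, so that $x\le C\theta$. Write
$$ut=\frac xmN+\frac xm\sum_c(Y_c-1)+\frac{u\eta}E\sC.$$
We have $\BE|xN/m-\gamma/m|\le Cx+C\sqrt{x/m}\le C\theta$. With \eqref{trunc}, this gives $\BE\min(|ut-\gamma/m|,1)\le C\theta$. By the concentration of $\gamma$,
\begin{equation}\label{dev}
\BP[|ut-\alpha/m|\ge y]\le C\theta/y\qquad(w/4\le y\le1).
\end{equation}
This implies (H3).

\step{Step 2: Low frequencies.} The characteristic function of $E^2t$ is $F=\phi^k(1+\Psi)^{-\alpha}e^{-\eta E|\xi|}$, where
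$$\phi(\xi)=\frac1x\int_0^x\BE e^{i\xi Y_y^-}dy,\qquad\Psi(\xi)=\frac1x\int_x^1\BE(1-e^{i\xi Y^+_y})\,dy .$$
Note that $\re\Psi\ge0$. Let $x\le1/2$. By \eqref{trunc},
\begin{equation}\label{Psi}
x\Psi(\xi)=(1-x)(1-e^{i\xi})+O(\theta|\xi|)\qquad(E^{-10}\le|\xi|\le1).
\end{equation}
In this range, $\im\Psi$ has the sign of $-\xi$ and modulus at least $|\xi|/(4x)$. Also, by (H2), a child with position in $[1/2,1]$ has $Y\in[2/3,2]$ with probability at least $1/2$. Hence $\re\Psi\ge c\xi^2/x$ for all $|\xi|\le1$. For $\alpha\ge m/10$, these two bounds give
\begin{equation}\label{low}
E^2\int_{-1}^1|1+\Psi|^{-\alpha}d\xi\le Cb(u),\qquad b(u):=\begin{cases}\sqrt m\,u,&u\ge E^{-4},\\ E\sqrt u,&u<E^{-4}.\end{cases}
\end{equation}
Let $Q$ be the largest probability that the sum of $Y_c$ over the young children lies in an interval of length one. Esseen's inequality gives $E^2Q\le Cm(1+u)$. This also holds for $x>1/2$, since then $E^2\le2mu$.

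\step{Step 3: A crude bound.} Let $k,\alpha\ge m/10$. To an old child with scaled position $u'$ and variable $t'$, assign the cost $\chi=e^{u'}(1+t'^2)$. By (H4), given $u'$, the density of $Y'=1/(1-t')$ at a point $y$ is at most $3m\chi/(1+y^2)$.

Take $21$ old children, and split according to which of them has the least cost. Given the other $20$, its value has on this event a density at most $3m\min_{j\le20}\chi_j/(1+y^2)$. Convolving with the young children, we get
$$q\le CE^2Q\,m\,\BE\min_{j\le20}\chi_j .$$
Bound the minimum by the geometric mean. By Cauchy--Schwarz,
$$\BE\min_{j\le 20}\chi_j\le(\BE e^{u'/10})^{10}\big(\BE(1+t'^2)^{1/10}\big)^{10}.$$
By (H2), $\BE[|t'|^{1/5}\mid u']\le C(1+u'^{-2/5})$. Since $u'$ is uniform on $[0,u]$, we conclude that
\begin{equation}\label{crude}
q\le Cm^2e^u(1+u)^{-9}(1+u^{-4}).
\end{equation}
In particular, $q\le e^u$ when $u\ge m^{1/4}$.

\step{Step 4: High frequencies.} Let $u\le m^{1/4}$ and $k,\alpha\ge m/3$. Integrate the law of $Y$, restricted to $[5/4,3]$, over $u'\in[2,3]$ or over $u'\in[3,4]$. By (H1) and (H3), the resulting measure has mass at least $1/2$ and density at most $30$. So it integrates $1-\cos(\xi y+\omega)$ to at least $c$, for all $|\xi|\ge1$ and all $\omega$. Therefore, for $|\xi|\ge1$, we have $\re\Psi\ge c/u$ if $u\le3$, and $|\phi|\le1-c/u$ if $u>3$.

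Split the family into three parts, each with both parameters at least $m/10$. For $|\xi|\ge1$, the characteristic function of the first part is at most $(1+c/u)^{-m/10}$. For the other two parts use Cauchy--Schwarz, Plancherel's identity and \eqref{crude}. We get
\begin{equation}\label{high}
E^2\int_{|\xi|\ge1}|F|\,d\xi\le C(1+c/u)^{-m/10}m^2e^u(1+u^{-4})\le u .
\end{equation}
Fourier inversion and \eqref{low} now give $q\le Cb(u)$. Together with Step 3, this shows that for $k,\alpha\ge m/3$,
\begin{equation}\label{sup}
q\le Cb(u)\quad(u\le m^{1/4}),\qquad q\le m\min(1,u^{1/4})e^u\quad(\text{all }u).
\end{equation}
This proves (H4) and (a). In the remaining steps the family is full, so that \eqref{sup} applies to its two halves.

\step{Step 5: A local limit theorem.} Let $E^{-4}\le u\le\log m$, and let $f_\alpha$ be the density of $\gamma/m$. The characteristic function of $\gamma/x$ is $F_0=(1-i\xi/x)^{-\alpha}$. For $E^{-10}\le|\xi|\le1$, the bounds \eqref{trunc} and \eqref{Psi} give
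$$|\phi^k-1|\le Cm\theta|\xi|/x,\qquad|\Psi+i\xi/x|\le C(\theta+|\xi|)|\xi|/x .$$
On the segment from $\Psi$ to $-i\xi/x$, the real part is nonnegative and the imaginary part has modulus at least $|\xi|/(4x)$. Thus
$$|F-F_0|\le Cm(\theta+|\xi|)\frac{|\xi|}x\Big(1+\frac{\xi^2}{16x^2}\Big)^{-\alpha/2}.$$
The integral of the right side is at most $Cx\theta$. After multiplication by $E^2$, the remaining frequencies contribute $O(u)$, by \eqref{high} and the formula for $F_0$. Hence $|q(t)-uf_\alpha(ut)|\le Cm\theta u$.

For $|ut-1|\le w$ we may replace $f_\alpha$ by $f_m$, with an error $O(w\sqrt m)$. For $|ut-1|>w$, we use instead the splitting bound with \eqref{dev} and \eqref{sup}. Altogether,
\begin{equation}\label{llt}
|q(t)-uf_m(ut)|\le Cu\,\psi(ut),\qquad \psi(s):=\begin{cases}m\theta,&|s-1|\le w,\\ \sqrt m\,\theta/\min(1,|s-1|),&|s-1|>w.\end{cases}
\end{equation}
The integral of $\psi$ over any fixed bounded interval is $O(m^{-0.04})$.

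\step{Step 6: Tails.} Let $|t|\ge\delta$. For $u<E^{-4}$, the splitting bound, (H2) and \eqref{sup} give
\begin{equation}\label{small}
q(t)\le CE\sqrt u\,\min\big(1,(u\sqrt{|t|})^{-1}\big)\le CEu^{3/8}|t|^{-1/16}.
\end{equation}
For $u\ge E^{-4}$ and $u|t|\ge128$, we claim that
\begin{equation}\label{big}
q(t)\le\frac{C\kappa}{ut^2}+Cmu^{1/4}e^{-mu|t|/200}.
\end{equation}
Put $S=E^2|t|$, so that $xS=mu|t|$. We bound the contributions of four events to $q(t)$.

First, suppose that the Cauchy term in \eqref{real} has modulus at least $|t|/4$. This contributes at most $C\eta/(Et^2)\le C\kappa/(ut^2)$.

Second, suppose that $N\ge S/8$. Then one half of the family has $N'\ge S/16$ children. Since $\BE e^{xN'/4}\le e^m$, this has probability at most $e^{-mu|t|/128}$. The splitting bound and \eqref{sup} give the second term of \eqref{big}.

Third, suppose that some child has $|Y|\ge S/50$. Select this child and use \eqref{tail}. The contribution is at most $CE^2(m/x)\kappa S^{-2}=C\kappa/(ut^2)$.

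In the remaining case, the children with $2<|Y|<S/50$ have $\sum|Y|\ge S/2$. Select one of them. By \eqref{tail}, this gives a density factor at most $CE^2m/u$. The others satisfy $\sum50|Y|/S\ge24$. Given $\gamma$, the mean of this sum is at most $C(1+\gamma/m)\kappa\log S/(u|t|)$. By Chernoff's bound, the contribution is at most
$$CE^2\,\frac mu\Big(\frac{\kappa\log S}{u|t|}\Big)^{24}\le CE^2\,\frac mu\,\frac{E^{-12}}{u^2t^2}\le\frac{C\kappa}{ut^2}.$$
Here we used $\kappa\le E^{-3/4}$ and $\log S\le6\log E+\log(u|t|)$. This proves \eqref{big}.

\step{Step 7: Integration in $u$.} Let $\bar q_u$ be the least of the applicable upper bounds \eqref{sup}--\eqref{big}. Let $\underline q_u$ be the positive part of the lower bound in \eqref{llt} where that applies, and zero elsewhere.

For $|t|\ge\delta$, split the range of $u$ at $E^{-4}$ and $128/|t|$. By \eqref{small}, the range $u<E^{-4}$ contributes at most $CE^{-1/2}|t|^{-1/16}$ to $\int\bar q_u\,du/u$. By \eqref{llt}, the middle range contributes at most $(1+o(1))/|t|$. By \eqref{big}, the last range contributes at most $C\kappa/|t|+e^{-cm}|t|^{-1/4}$. This gives (b) and the upper bound in (c). The lower bound in (c) follows from \eqref{llt}.

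For $1/5\le t\le3/2$, the same splitting gives
$$\int q(t)\,du\le t^{-2}+C\kappa\log(1/\kappa)+o(1)\le30.$$
This is (H1), and the induction is complete. With the weight $u\,du$, the splitting gives (e). Finally, $u\le2$ and $|t|\le\delta$ imply $|ut-1|\ge1/2$, so (d) follows from \eqref{llt} and \eqref{sup}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dos}]
Let $q_u$ now be the density of $t$ for the family of the root. For $E\ge m^{4/5}$,
$$\frac1\pi\BE\im R_{oo}=\frac1E\int_0^12x\,q_{x/\kappa}(1)\,dx=\frac{2m^2}{E^5}\int_0^{1/\kappa}u\,q_u(1)\,du .$$
By (e), this is of order $m^2E^{-5}$. For $E\le m^{4/5}$, Proposition \ref{bulk} gives $\BE\im R_{oo}\le m^2$. So the Poisson transform of $\mu_m$ is locally bounded as $\eta\to0$. This proves absolute continuity, local boundedness and the tail bounds.

Almost surely, $R_{oo}(E-i0)$ is finite and nonzero for almost every $E$. By Proposition \ref{bulk}, Fatou's lemma and \eqref{rec}, its imaginary part is then positive for almost every $|E|\le m^{4/5}$. So $\mu_o$, and hence $\mu_m$, has an almost everywhere positive density there.
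\end{proof}

\section{Localization}\label{sec:loc}

Fix a compact interval $I\subset((1+\ve)E_*,\infty)$. For $0<s<1$, define
$$\Xi_r=\sum_\pm\int_0^1\BE_x^\pm\sum_{|v|=r}|R_{ov}|^s\,dx ,$$
where $\BE^\pm_x$ refers to a tree whose root $o$ has type $\pm$ and position $x$.

\begin{prop}\label{fm}
Let $m\ge m_0(\ve)$. There are $s<1$ and $C_I,c_I>0$ such that $\Xi_r\le C_Ie^{-c_Ir}$ for all $r$, all $E\in I$ and all $\eta\le E^{-10}$.
\end{prop}

\begin{proof}
We take $\delta$ small in terms of $\ve$, and then $m$ large. Choose $s\in[0.99,1)$ with $E^{1-s}\le1+\delta$ on $I$. By \eqref{path}, Lemma \ref{jensen} and the path formula, $\Xi_r$ is at most the sum over the two root types of
\begin{equation}\label{pathint}
\int\BE|\det J|^{-s}\prod_{i=0}^r\frac{(m+1)\,du_i}{u_i}.
\end{equation}
Here the diagonal entries $E(1-t_i)$ are real, and they are independent given the positions.

\step{Step 1: Decoupling.} Call a vertex \emph{typical} if it is quiet with $u>2$, or active with $u\le2$. Fix which vertices are quiet and which are typical, and fix the positions of the quiet vertices.

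The law of a quiet $t_i$ depends on the positions of its active neighbors only through the orientations of the edges to them. Such an orientation is determined when both endpoints are typical. For the other quiet--active edges, sum over both orientations and drop the constraints on the positions. This costs a factor at most $4$ for each atypical vertex. The laws of the quiet variables no longer depend on the active positions, and we condition on these variables.

Now bound each active density by $\bar q$ and integrate over the active positions. A typical active vertex gets the measure $(m+1)\Pi_1(t)\,dt$, and an atypical one gets $(m+1)\Pi_2(t)\,dt$, where
$$\Pi_1(t)=\mathbf 1_{|t|>\delta}\int_0^2\bar q_u(t)\frac{du}u,\qquad\Pi_2(t)=\mathbf 1_{|t|>\delta}\int_2^{1/\kappa}\bar q_u(t)\frac{du}u .$$
Put $\pi_1=1+3\delta$ and $\pi_2=\delta$. By (b) and (c) of Proposition \ref{dens}, we have $\Pi_i(t)\le\pi_i$ for $|1-t|\le2\delta$, and $\Pi_i(t)\le C_\delta(1+|1-t|)^{-1/16}$ for all $t$.

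\step{Step 2: One active vertex.} Let $W(y)=1$ for $|y|\le\delta$, and $W(y)=K_\delta|y|^{-1/32}$ otherwise, where $K_\delta$ is large. We claim that for $0<\tau\le1/E$, $|\beta|\le4/E^2$ and all real $y$,
\begin{equation}\label{one}
\int\Pi_i(1-w-y-\beta)\,|w|^{-s}\,W(\tau^2/w)\,dw\le\big(4\pi_i\log(1/\tau)+C_\delta\big)W(y).
\end{equation}
For $|w|\le\delta/2$, the first factor is at most $\pi_iW(y)$, by the choice of $K_\delta$. Also
$$\int_{|w|\le\delta/2}|w|^{-1}W(\tau^2/w)\,dw\le4\log(1/\tau)+C_\delta.$$
For $|w|>\delta/2$, we have $W(\tau^2/w)=1$. Since $s\ge0.99$, this part of the integral is at most $C_\delta(1+|y|)^{-1/32}$. This proves \eqref{one}. Since $s<1$, the same argument bounds the integral without the factor $W(\tau^2/w)$ by $C_{\delta,s}W(y)$.

\step{Step 3: Summation.} Apply Lemma \ref{schur}, change variables from the active values $t^{(j)}$ to the pivots $w_j$, and integrate $w_\ell,w_{\ell-1},\dots,w_1$ in this order. The last active vertex contributes a constant. The others are bounded by \eqref{one}, with $\log(1/\tau_j)\le(1+\delta)(k_j+1)\log E$. The result does not depend on the quiet values.

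By (d), a quiet vertex has total mass at most $(m+1)\log(1/\kappa)$, including the factor $4$ for the atypical case. Put
$$a=(1+C\delta)\frac{4m\log E}E,\qquad b=(1+C\delta)\frac{m\log(E^2/m)}E .$$
After summing over the typical and atypical cases, every quiet vertex contributes at most $b$. Every active vertex except the last contributes at most $(k+1)a$, where $k$ is the length of the block following it. Therefore, if $\lambda\ge1$ and $\lambda b<1$,
$$\sum_r\lambda^r\,\Xi_r\le\frac{C_I}{(1-\lambda b)^2}\sum_{j\ge0}\Big(\frac{\lambda a}{(1-\lambda b)^2}\Big)^j .$$
Both $a$ and $b$ decrease with $E$. With $c_1=(1+\ve)(3+2\sqrt2)$, we get $a\le(4+C\delta)/c_1$ and $b\le(1+C\delta)/c_1$ on $I$. Since $4/c_1<(1-1/c_1)^2$, the series converges for some $\lambda>1$ once $\delta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Select a child $c$ of the root. The remaining children form a full family. By Proposition \ref{dens}(a) and Cauchy smoothing,
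\begin{equation}\label{weg}
\BE[\im R_{oo}\mid x_o,\TT_c]\le\pi me^{1/\kappa}/E .
\end{equation}
Let $X_r=\eta\sum_{|v|=r}|R_{ov}|^2$ with $r\ge2$. Let $U_c=\sum|R^{c'}_{c'v}|^s$, where $c'$ runs over the children of $c$ and $v$ runs over the descendants of $c'$ with $|v|=r$. By \eqref{rec} and \eqref{path},
$$\eta\sum_{v\in\TT_c,\,|v|=r}|R^c_{cv}|^2\le\im g_c\cdot\min\Big(1,\sum_{c',v}|R^{c'}_{c'v}|^2\Big)\le\im g_c\cdot U_c^{1/2}.$$
Since $|R_{oo}|^2\im g_c\le\im R_{oo}$, we get $X_r\le\im R_{oo}\sum_cU_c^{1/2}$. If $c$ has position $y$, then $\BE U_c\le(m+1)\Xi_{r-2}/y$. Thus \eqref{weg} gives
$$\BE X_r\le C_I\int_0^1(\Xi_{r-2}/y)^{1/2}dy\le C_Ie^{-c_Ir/2}.$$

By Theorem \ref{dos}, $\mu_o$ almost surely has no atom at the endpoints of $I$. As $\eta\to0$, the identity \eqref{rec} and Wiener's theorem give
$$\frac1\pi\int_I\sum_rX_r\,dE\to\mu_o(I),\qquad\frac1\pi\int_IX_r\,dE\to\sum_{|v|=r}\sum_{\lambda\in I}|P_\lambda(o,v)|^2 .$$
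All these quantities are at most $1$, so we may take expectations. The second limit gives the stated decay. The exponential bound also lets us sum that limit over $r$, which yields
$$\BE\mu_o(I)=\BE\sum_{\lambda\in I}\|P_\lambda\delta_o\|^2 .$$
So $\mu_o$ is almost surely pure point on $I$. By unimodularity, a property that holds almost surely at the root holds almost surely at every vertex \cite{AlLy}. Hence $A$ has pure point spectrum in $I$.
\end{proof}

\section{Delocalization and proof of Theorem \ref{main}}\label{sec:deloc}

For almost every $E$, the boundary values $g_v(E-i0)$ are almost surely all finite and nonzero. Fix such an $E$ in $[m^{4/5},(1-\ve)E_*]$. A \emph{standard tree} is the tree below a young vertex whose position is uniform on $[1/2,1]$.

\begin{prop}\label{pos}
Let $m\ge m_0(\ve)$. In a standard tree, $\im g_o(E-i0)>0$ with positive probability.
\end{prop}

\begin{proof}
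Suppose not. By \eqref{rec}, all boundary values in the tree are almost surely real. For almost all positions, the boundary value of $a_i$ for a side family is then the weak limit of its smoothings. So its law satisfies the lower bounds of Proposition \ref{dens}.

Call a path $o=v_0,\dots,v_r$ a \emph{candidate} if all its positions are at least $\kappa/2$, the vertex $v_{r-1}$ has $u\le2$, and $v_r$ has position in $[1/2,1]$. The subtree at the endpoint of a candidate is again a standard tree. Put $M_{v_r}=T_{a_0}\cdots T_{a_{r-1}}$.

\step{Step 1: Many contracting paths.} We claim that there is $r$ such that, at $\eta=0$ and for every unit vector $e\in\mathbb R^2$,
\begin{equation}\label{many}
\BE\,\#\{\text{candidates of length }r:\ \|M_{v_r}e\|\le1/2\}\ge4 .
\end{equation}
Take $\delta$ small and $k_*$ large in terms of $\ve$, and define
$$\Lambda=\sum_{k=0}^{k_*}(1-C\delta)(k+1)\frac{4m\log E}E\Big((1-C\delta)\frac{m\log(E^2/m)}E\Big)^k .$$
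Put $c_2=(1-\ve)(3+2\sqrt2)$. In our range of $E$, both $m\log E/E$ and $m\log(E^2/m)/E$ are at least $(1-o(1))/c_2$. Since $\sum_{k\ge0}4(k+1)c_2^{-k-1}>1$, we can arrange that $\Lambda>1$.

We count only candidates of the following form. The root is quiet. It is followed by a \emph{main segment} of $\ell+1$ active vertices, separated by $\ell$ quiet blocks of length at most $k_*$. Then come four more active vertices, and then the endpoint. The quiet vertices have $u>2$. The active vertices have $1/2\le u\le2$ and $|1-t|\le3\delta$.

All quiet--active orientations are then determined, so we may condition on the quiet vertices. By the path formula and Proposition \ref{dens}(c), each active entry $a$ has, after integration over its position, density at least $(1-4\delta)m/E$ on $|a|\le3\delta E$. Each quiet vertex of the main segment has mass at least
$$(m-1)\int_2^{1/\kappa}\Big(1-\frac{10}{\delta u}\Big)\frac{du}u\ge(1-\delta)\,m\log(1/\kappa).$$
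Use these lower bounds as weights. Let $\nu$ be the resulting measure on the product $M$ of the transfer matrices of the root and the main segment, summed over the block lengths. In the rest of this step, constants may depend on $m$, $E$, $\delta$ and $k_*$, but not on $\ell$.

Fix $|y|\le1$. Let $J$ be the matrix of the main segment, with $y$ subtracted from the entry farthest from the root. Apply Lemma \ref{schur} starting from that end, so that $y/E$ is added to $\beta_1$. Restrict the pivots to
$$\tau_j^2/\delta\le|w_j|\le\delta\quad(j\le\ell),\qquad\delta/2\le|w_{\ell+1}|\le\delta .$$
This forces $|1-t^{(j)}|\le3\delta$ for all $j$. The transfer matrices of the main segment map $(1,y)^{\top}$ to $\det J\cdot(1,1/(Ew_{\ell+1}))^\top$. Hence $\|M(1,y)^\top\|\le C|\det J|$. For $j\le\ell$, the integral of $1/|w_j|$ over its range is
$$2\log(\delta^2/\tau_j^2)\ge(1-\delta)\,4(k_j+1)\log E .$$
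Multiplying and summing over the block lengths, we obtain
$$\int\|M(1,y)^\top\|^{-1}d\nu\ge c\Lambda^\ell .$$
The singular values of $M$ are $\|M\|^{\pm1}$. Therefore
$$\int_{-1}^1\|M(1,y)^\top\|^{-1}dy\le\frac{C\log(2\|M\|)}{\|M\|}\le\frac{C\ell}{\|M\|},$$
and so $\int\|M\|^{-1}d\nu\ge c\Lambda^\ell/\ell$. There are $O(\ell)$ possible lengths, and one of them contributes at least $c\Lambda^\ell/\ell^2$. Now integrate over the four extra active vertices with Lemma \ref{tune}. For the corresponding $r$, the left side of \eqref{many} is at least $c\Lambda^\ell/\ell^2$, uniformly in $e$. Taking $\ell$ large proves the claim.

\step{Step 2: A contradiction.} Fix this $r$. For $\eta>0$, put
$$Z_v=\frac{\im g_v}{1+|g_v|^2},\qquad e_v=\frac{(1,g_v)^\top}{\sqrt{1+|g_v|^2}} .$$
Let $v$ be the endpoint of a candidate, and let $D=\prod_{i<r}g_{v_i}^{-1}$. Then $M_v(1,g_v)^\top=D\,(1,g_o)^\top$, and $\im g_o\ge|D|^{-2}\im g_v$ by \eqref{rec}. Hence
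\begin{equation}\label{Z}
Z_o\ge Z_v/\|M_ve_v\|^2 .
\end{equation}
Fix a small $p>0$. Choose $Z_*=Z_*(\eta)>0$ with $\BP[Z_o>Z_*]\le p\le\BP[Z_o\ge Z_*]$. Mark an endpoint $v$ if $Z_v>Z_*$, and break the tie $Z_v=Z_*$ by an independent coin, so that the probability of a mark is exactly $p$. Let $N$ count the marked endpoints with $\|M_ve_v\|<1$. By \eqref{Z}, $N\ge1$ implies $Z_o>Z_*$. So $\BP[N\ge1]\le p$.

The number of candidates has a finite second moment, because their positions are bounded below. As $\eta\to0$, $M_v$ and $e_v$ converge almost surely to real limits. The mark and the limit of $e_v$ depend only on $\TT_v$ and the coin, and in the path formula these are independent of $M_v$. So \eqref{many} and dominated convergence give $\liminf_{\eta\to0}\BE N\ge4p$.

Given the set of candidates, the subtrees at their endpoints are independent standard trees. Hence $\BE N(N-1)\le C'p^2$, with $C'$ independent of $p$ and $\eta$. It follows that
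$$p\ge\liminf_{\eta\to0}\BP[N\ge1]\ge4p-C'p^2 .$$
This is false for small $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
First consider $|E|\le m^{4/5}$. By Proposition \ref{bulk} and Fatou's lemma, the Poisson transform of $\mu_o$ is almost surely bounded in $L^2$ of this interval along some sequence $\eta\to0$. So $\mu_o$ is absolutely continuous in its interior. Positivity of the density was shown in the proof of Theorem \ref{dos}.

Now let $I=[m^{4/5},(1-\ve)E_*]$. Take $E\in I$ as above, and let $p_0>0$ be the probability in Proposition \ref{pos}. Starting from any vertex, pass repeatedly to the first old child. The positions along this ray tend to $0$. An old vertex at $x\le1/2$ has no child in $[1/2,1]$ with $\im g(E-i0)>0$ with probability $(1+p_0/(2x))^{-m-1}$, which tends to $0$ with $x$. By \eqref{rec}, a positive imaginary part passes to all ancestors. Hence $\im g_v(E-i0)>0$ almost surely, for every $v$. This gives the positivity of the density on $I$.

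Let $c$ be the first old child of the root. Since $|R_{oo}|\le1/\im g_c$, the bound \eqref{weg} gives
$$\BE[\im R_{oo};\,|R_{oo}|>L]\le C_I\,\BP[\im g_c<1/L].$$
The right side tends to $0$ if we let $\eta\to0$ and then $L\to\infty$. So $\im R_{oo}$ is uniformly integrable as $\eta\to0$. Its expectation is bounded on $I$, by \eqref{weg}. By dominated convergence,
$$\BE\mu_o(I)=\lim_{\eta\to0}\frac1\pi\int_I\BE\im R_{oo}\,dE=\frac1\pi\int_I\BE\im R_{oo}(E-i0)\,dE .$$
The right side is the expected mass of the absolutely continuous part of $\mu_o$ on $I$. So $\mu_o$ almost surely has no singular part on $I$. By unimodularity, the same holds at every vertex.
\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
Couple the rooted graphs so that they converge locally almost surely. Essential self-adjointness gives strong resolvent convergence. Hence the spectral measure at the root converges weakly to $\mu_o$, and
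$$\Theta_f(s,r)=\BE\sum_{|v|\le r}|(e^{isA}f(A))_{vo}|^2 .$$
In case (i), this tends to $0$ as $s\to\infty$, by the Riemann--Lebesgue lemma. In case (ii), $f(A)\delta_o$ lies in the closed span of the eigenvectors. Its orbit under $e^{isA}$ is therefore precompact, which gives the claim.

It remains to count eigenvectors. The probability measures with an atom of mass at least $\delta^2$ in $I$ form a weakly closed set, and $\mu_o$ almost surely lies outside it. So the expected number of vertices of $G_{m,n}$ whose spectral measure has such an atom is $o(n)$. Each eigenvector counted in (i) has a coordinate of modulus at least $\delta$ at one of these vertices. Each vertex serves at most $\delta^{-2}$ vectors of an orthonormal basis.
\end{proof}

\section{Appendix}

\noindent\textbf{Proof of Lemma \ref{tune}:}
If $\|M\|\ge10^4$, take any $a_1\in[2,3]$. Otherwise take any $a_1\in[10^8,10^8+1]$. In both cases $\tilde M=MT_{a_1}$ satisfies $2500\le\|\tilde M\|\le10^9\|M\|$. By the singular value decomposition, there is a unit row vector $l$ such that, for all $e'$,
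$$\|\tilde Me'\|\le\|\tilde M\|\,|le'|+\|e'\|/\|\tilde M\|.$$
Take $|a_2|,|a_4|\in[2,3]$, with signs chosen so that no cancellation occurs in the first entries of $\xi=lT_{a_2}$ and $y=T_{a_4}e$. Then $|\xi_1|\ge\max(1,2|\xi_2|)$ and $|y_1|\ge\max(1,2|y_2|)$. The function
$$\xi T_{a_3}y=\xi_1(a_3y_1-y_2)+\xi_2y_1$$
vanishes at some $a_3\in[-1,1]$, and its slope has modulus at most $16$. Let $a_3$ be within $1/(64\|\tilde M\|)$ of this zero, and put $e'=T_{a_2}T_{a_3}T_{a_4}e$. Then $\|e'\|\le64$, and so $\|\tilde Me'\|\le1/4+64/2500<1/2$. \qed

\medskip
\noindent\textbf{Proof of Lemma \ref{stab}:}
Recall that $\re\zeta\ge0\ge\im\zeta$ and $|\zeta|\le1$, with $|\zeta|=1$ unless $\kappa=1$. We allow real $\zeta$. If $\im h>0$, the integrand of $\Phi(h)$ has positive imaginary part. We argue along sequences, and pass to subsequences freely.

\emph{Small $\kappa$.} Suppose that $\kappa\to0$, $\kappa h\to0$, $\im h>0$, $\lambda\to1$ uniformly, and $h=\BE\Phi(\lambda h)+o(\kappa)$. With $\omega=\kappa\lambda h/\zeta$,
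$$\Phi(\lambda h)=\frac1\zeta\Big(1+\omega\int_0^1\frac{dx}{x-\omega}\Big)=\frac1\zeta+O\big(|\omega|\log(1/|\omega|)\big).$$
So $|h|\to1$. The same formula gives the last claim of the lemma for small $\kappa$, and for the other $\kappa$ that claim follows from (B1). If $\zeta$ has a non-real limit, then $\im h$ has a positive limit. If $\zeta\to1$, keep only the range $\kappa/2\le x\le2\kappa$:
$$\im\Phi(\lambda h)\ge\frac\kappa2\im\Big[\frac1\zeta\big(\log(2\zeta-\lambda h)-\log(\zeta/2-\lambda h)\big)\Big]=\frac\kappa2(\pi-o(1)).$$
Here we use the branch of the logarithm on the lower half-plane. In both cases, $\im h\ge\kappa$ eventually.

\emph{Exact solutions.} We claim that there is $K_0\ge2$ such that every solution of $h=\Phi(h)$ with $\im h>0$ satisfies (B1) with constant $K_0$. Taking imaginary parts in the equation gives
\begin{equation}\label{ward}
\int_0^1\frac{\kappa x\,dx}{|\zeta x-\kappa h|^2}\le1 .
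\end{equation}
By Cauchy--Schwarz, $|h|\le\kappa^{-1/2}$. So the previous paragraph rules out a sequence of counterexamples with $\kappa\to0$.

Any other sequence of counterexamples has a limit with $\kappa>0$ and real $h$. By Fatou's lemma, \eqref{ward} holds in the limit. Thus $h\ne0$, the denominator $\zeta x-\kappa h$ has no zero in $[0,1]$, and $h=\Phi(h)$. If $\zeta$ is not real, then $\im\Phi(h)>0$. If $\zeta$ is real, then $\Phi(h)$ has the sign of $-h$. Both are impossible, and the claim follows.

\emph{Conclusion.} Put $K=4K_0$. If the lemma fails for every $c_0$, take a sequence of counterexamples with $c_0\to0$. The first paragraph excludes $\kappa\to0$. If $\kappa$ has a positive limit, then by (B1), $h$ converges to an exact solution with positive imaginary part. This limit satisfies (B1) with constant $K_0$, so $h$ eventually satisfies it with constant $2K_0=K/2$. This is a contradiction. \qed

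\end{document}
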